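\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Lg}{\mathscr L}
\newcommand{\F}{\mathscr F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}

\begin{document}

\title{On the lattice of subshifts of a morphic subshift}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Henry described and computed the minimal components of a substitution subshift. We describe all the subshifts of an arbitrary morphic subshift and show that their lattice is computable, with no assumption of primitivity, growth or recurrence. Equality and inclusion of morphic subshifts are decidable as well. The proof goes through two other results: the equality of two morphic words is decidable, which solves the HD0L $\omega$-equivalence problem, and the morphic points of a morphic subshift are exactly the images of the quasi-fixed points.
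\end{abstract}

\section*{Introduction}

The subshift $X_\sigma$ generated by a substitution $\sigma$ need not be minimal, but it contains only finitely many subshifts, as proved in full generality by B\'eal, Perrin and Restivo \cite{BPR}. Henry \cite{Henry} determined the smallest ones: a minimal component is either generated by a computable restriction of a power of $\sigma$, or is a computable periodic orbit over bounded letters. His paper ends with two questions. Can one compute the larger components and the way they are nested? And what happens for morphic subshifts, the letter-to-letter images of substitution subshifts?

When all letters are growing, Byszewski, Konieczny and Krawczyk \cite{BKK} listed the transitive subsystems of $X_\sigma$, and they left the non-growing case open. Minimality and some forms of transitivity can be decided under additional hypotheses \cite{BPR,Bartholdi}. For morphic subshifts, a list of components does not even give their number, since a coding can merge components that have nothing in common in $X_\sigma$. One has to decide whether two morphic subshifts are equal. This is possible for automatic words (Fagnot \cite{Fagnot}) and for uniformly recurrent words (Durand and Leroy \cite{DL}). The general problem is stated as open in \cite[Section 10.3]{DL}, in terms of languages, and already for substitution subshifts in \cite{BPR}.

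Two obstacles stand in the way. The first is to decide whether two morphic \emph{words} are equal, which is the HD0L $\omega$-equivalence problem. It was solved for purely morphic words by Culik and Harju \cite{CH} and for primitive substitutions by Durand \cite{DurandPrim}; see \cite{Zantema} for a recent discussion of the open general case. The second is to know which points of a morphic subshift are morphic. Krawczyk \cite{Krawczyk} conjectured, for growing substitutions, that they are the images of the quasi-fixed points. She proved the analogue for automatic words, and noted that the minimal case follows from the work of Holton and Zamboni \cite{HZ}.

In this paper we remove both obstacles, for all substitutions, and we deduce that the lattice of subshifts of a morphic subshift is computable. The main idea is to look at the \emph{first} occurrence of each gap length between consecutive occurrences of a factor. These positions depend only on the word, yet they follow the hierarchical structure of every substitution that generates it. They therefore synchronize any two presentations.

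Several ingredients come from earlier work. Separating bounded from unbounded gaps is the strategy of the proof of Cobham's theorem for substitutions \cite{DR,DurandCobham}, and counting overlaps between tiles is a classical method for self-similar tilings \cite{Solomyak}. Section~\ref{sec:comp} adapts the idempotent substitutions of \cite{BKK} and the analysis of bounded factors and fixed points of \cite{Henry,BPR}.

\section{Preliminaries}

\subsection{Notations}

\subsubsection*{Words and subshifts}

We write $u\sqsubset v$ if $u$ is a factor of $v$ and $u\preceq v$ if it is a prefix. The number of occurrences of a letter $c$ in $u$ is $|u|_c$, and $\Lg(\cdot)$ is the set of factors of a word or of a subshift. For $z\in A^\Z$ we put $z^+=z_0z_1\cdots$ and $z^-=z_{-1}z_{-2}\cdots$. The shift is $T$, subshifts are non-empty, and $X(z)$ is the orbit closure of $z$. The \emph{transitive components} of a subshift $X$ are the $X(z)$ for $z\in X$. For positive sequences, $u_n\asymp v_n$ means that $u_n=O(v_n)$ and $v_n=O(u_n)$.

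\subsubsection*{Substitutions}

A \emph{substitution} is a non-erasing morphism $\sigma:A\to A^+$, and a \emph{coding} is a letter-to-letter morphism. As in \cite{Henry}, $B$ is the set of \emph{bounded} letters, those $c$ for which $|\sigma^n(c)|$ is bounded, and $C=A\setminus B$ is the set of \emph{growing} letters. Both are computable, and we assume $C\ne\emptyset$. The subshift $X_\sigma$ consists of the $z\in A^\Z$ whose factors all occur in words $\sigma^n(c)$. A \emph{morphic subshift} is a set $f(X_\sigma)$ where $f$ is a coding.

A point $z$ is \emph{quasi-fixed} if $\sigma^m(z)=T^j(z)$ for some $m\ge1$ and $j\in\Z$. This property is preserved by $T$ and by $\sigma$, and does not change if $\sigma$ is replaced with a power.

\subsubsection*{Morphic words}

If $\sigma(a)\in aA^+$, the words $\sigma^n(a)$ converge to an infinite word $\ba=\sigma^\omega(a)$, and we then discard the letters that do not occur in $\ba$. The image of $\ba$ under a coding is a \emph{morphic word}. A point $z$ is \emph{morphic} if $z^+$ and $z^-$ are. Algorithms receive these objects through their substitutions and codings. The factors $\sigma^n(\ba_i)$ in $\ba=\sigma^n(\ba_0)\sigma^n(\ba_1)\cdots$ are the \emph{tiles of level $n$}.

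\subsubsection*{Block substitutions}

Fix $k\ge1$. For an infinite word $y$, define $\hat y$ over the alphabet $A^k$ by $\hat y_i=y_{[i,i+k)}$. For $u\in A^k$, let $\hat\sigma(u)$ be the list of the first $|\sigma(u_0)|$ factors of length $k$ of $\sigma(u)$. Then $\hat\sigma(\hat y)=\widehat{\sigma(y)}$. Hence $y\mapsto\hat y$ embeds $X_\sigma$ in $X_{\hat\sigma}$, and $y$ is quasi-fixed if and only if $\hat y$ is. Also $\hat\ba=\hat\sigma^\omega(\hat\ba_0)$. It follows that the factors of length $k$ of a morphic word are computable, and that the word over $\{0,1\}$ indicating the occurrences of a given factor is morphic.

\subsection{Known tools}

\begin{theorem}[HD0L sequence equivalence, see \cite{Honkala}]\label{hd0l}
Given arbitrary morphisms $\sigma,\tau,f,g$ and words $u,v$, one can decide whether $f\sigma^n(u)=g\tau^n(v)$ for all $n\ge0$.
\end{theorem}

\begin{theorem}[Skolem--Mahler--Lech, see \cite{EPSW}]\label{sml}
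An integer linear recurrence sequence with infinitely many zeros vanishes on an infinite arithmetic progression. If moreover no quotient of two distinct non-zero characteristic roots is a root of unity, then it is eventually zero.
\end{theorem}

\begin{theorem}[{\cite[Theorem 3]{DurandUR}}]\label{ur}
A uniformly recurrent morphic word can be written $f(\sigma^\omega(a))$ with $\sigma$ primitive and $f$ a coding.
\end{theorem}

\begin{lemma}[see \cite{BPR}]\label{desub}
Every point of $X_\sigma$ is a shift of $\sigma(z)$ for some $z\in X_\sigma$.
\end{lemma}

Nothing is lost by using only substitutions and codings. We recall the argument, which is that of \cite{CN}.

\begin{lemma}\label{erasing}
Let $\sigma$ and $f$ be arbitrary, possibly erasing, morphisms.

(i) If $a\preceq\sigma(a)$ and $|f\sigma^n(a)|\to\infty$, then $\lim f\sigma^n(a)$ is effectively a morphic word.

(ii) Let $W$ be a finite set of words. The set of points whose factors all occur in words $f\sigma^n(w)$, $w\in W$, is empty or is effectively a morphic subshift.
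\end{lemma}
\begin{proof}
By Dickson's lemma we can find $i<j$ such that $|f\sigma^i(c)|\le|f\sigma^j(c)|$ for all $c$, with both sides vanishing for the same letters. In case (i) we also require strict inequality for $a$. Put $\iota(c)=(c,1)\cdots(c,|f\sigma^i(c)|)$. Cutting $\iota\sigma^{j-i}(c)$ into $|\iota(c)|$ non-empty words defines a substitution $\sigma'$ with $\sigma'\iota=\iota\sigma^{j-i}$, and there is a coding $f'$ with $f'\iota=f\sigma^i$. For (i), cut so that $|\sigma'(a,1)|\ge2$. For (ii), take each non-empty word $\iota\sigma^r(w)$ with $0\le r<j-i$ as the image of a new letter, and discard the letters that are not reachable from the new ones.
\end{proof}

In particular a word $u\,s\,\sigma(s)\,\sigma^2(s)\cdots$ with $s\neq\eps$ is effectively morphic: add a letter $\$\mapsto\$s$, and finally send $\$$ to $u$. The suffixes of such a word, and those of $\sigma^\omega(a)$, are again of this form.

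\subsection{Results}

Our main result extends the main theorem of \cite{Henry} from minimal components to all subshifts, and from substitution subshifts to morphic subshifts.

\begin{theorem}\label{main}
Let $\sigma$ be a substitution and let $f$ be a coding.

(i) There is an explicit finite set $\F\subset X_\sigma$ of quasi-fixed points, computable from $\sigma$, such that the subshifts of $f(X_\sigma)$ are exactly the sets $\bigcup_{z\in S}X(f(z))$ with $\emptyset\ne S\subset\F$.

(ii) One can decide which of these sets are contained in which. Thus the lattice of subshifts of $f(X_\sigma)$ (with $\emptyset$ added) is computable, and so are the numbers of its subshifts, of its transitive components and of its minimal components.
\end{theorem}

Part (i) is proved in Section~\ref{sec:comp}. Part (ii) depends on the next two theorems, proved in Sections~\ref{sec:words} and~\ref{sec:points}.

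\begin{theorem}\label{words}
One can decide whether two morphic words are equal.
\end{theorem}

\begin{theorem}\label{points}
Let $\tau$ be a substitution, $g$ a coding and $z\in g(X_\tau)$. The following are equivalent.

(a) The point $z$ is morphic.

(b) The word $z^+$ is morphic.

(c) We have $z=g(y)$ for a quasi-fixed point $y\in X_\tau$.
\end{theorem}

In Section~\ref{sec:lattice} we deduce Theorem~\ref{main} (ii), together with the following.

\begin{corollary}\label{decide}
The following properties are decidable.

(i) $z\in Y$, for a morphic point $z$ and a morphic subshift $Y$.

(ii) $X\subset Y$, and hence $X=Y$, for morphic subshifts $X$ and $Y$.

(iii) $\Lg(x)\subset\Lg(y)$, and hence $\Lg(x)=\Lg(y)$, for morphic words $x$ and $y$.

(iv) Recurrence of a morphic word.
\end{corollary}

\section{Transitive components}\label{sec:comp}

\subsection{Normal substitutions}

Write $u\equiv v$ if $\min(|u|_c,3)=\min(|v|_c,3)$ for every letter $c$, the first occurrences of the letters come in the same order in $u$ and $v$, and so do the last occurrences. This equivalence has finitely many classes and is preserved by morphisms.

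\begin{definition}
A substitution $\ph$ is \emph{normal} if $\ph^2(c)\equiv\ph(c)$ for all $c\in A$ and $\ph^2(c)=\ph(c)$ for all $c\in B$.
\end{definition}

A self-map of a finite set has an idempotent power, so every substitution has a computable normal power. If $\ph$ is normal, then $\ph^n(c)\equiv\ph(c)$ for $n\ge1$, and the powers of $\ph$ are normal. Write $c\to d$ if $d\sqsubset\ph(c)$; this relation is then transitive. A \emph{class} is a set $K=\{c\mid b\to c\to b\}$ where $b\to b$. The block $M_K$ of the incidence matrix indexed by a class is positive.

We call a linear recurrence sequence of non-negative integers \emph{regular} if it is eventually a polynomial in $n$, or is equivalent to $\kappa n^\nu\lambda^n$ with $\kappa>0$, $\nu\in\mathbb N$ and $\lambda>1$. Sums, shifts and partial sums of regular sequences are regular. A regular sequence is eventually constant or eventually strictly increasing.

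\begin{lemma}\label{regular}
If $\ph$ is normal, then $(|\ph^n(u)|_c)_n$ is regular for every word $u$ and letter $c$.
\end{lemma}
\begin{proof}
Group the paths in the graph of $\ph$ according to the classes they visit. The generating series becomes a finite sum of products of powers of $t$ and of entries of the matrices $(I-tM_K)^{-1}$. By Perron's theorem, each product that is not a polynomial has a unique pole $1/\lambda$ of least modulus, with $\lambda\ge1$. If $\lambda=1$, all the blocks involved equal $(1)$ and there is no other pole.
\end{proof}

\subsection{The set $\F$}

In the rest of this section, $\ph=\sigma^k$ is normal and $W=\{\sigma^r(c)\mid c\in A,\ 0\le r\le k\}$. Every factor of $X_\sigma$ occurs in some $\ph^n(w)$ with $w\in W$.

Let $d\in C$, and write $u_dd'\preceq\ph(d)$ with $u_d\in B^*$ and $d'\in C$. By normality, $v_dd'\preceq\ph(d')$ for some $v_d\in B^*$. Therefore
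\begin{equation}\label{prefix}
\ph(u_d)\,\ph(v_d)^{n-2}\,v_d\,d'\preceq\ph^n(d)\qquad(n\ge2).
\end{equation}
So $\ph^n(d)$ converges to a right-infinite word $\overrightarrow d$, equal to $\ph(u_d)\ph(v_d)^\omega$ if $v_d\neq\eps$ and to $\ph(u_d)\ph^\omega(d')$ otherwise. Read from the right, $\ph^n(d)$ likewise converges to a left-infinite word $\overleftarrow d$.

\begin{definition}
The set $\F$ consists of the following points:

(1) $\cdots\ph^2(p)\,\ph(p)\,p\,.\,c\,s\,\ph(s)\,\ph^2(s)\cdots$, where $\ph(c)=pcs$ with $p,s\ne\eps$;

(2) $\overleftarrow c.\ph(u)\overrightarrow d$, where $c,d\in C$, $u\in B^*$ and $cud$ is a factor of a word of $W$;

(3) ${}^\omega\ph(v)^\omega$, where $v\in B^+$ and, for some $d\in C$, the word $\ph(d)$ begins with $vd$ or ends with $dv$.

\noindent A point of $X_\sigma$ is \emph{generic} if it is not a shift of a point of $\F$.
\end{definition}

The points of $\F$ belong to $X_\sigma$, are quasi-fixed, and are effectively morphic.

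\begin{lemma}\label{fixed}
If $z\in X_\sigma$ belongs to $\ph^n(A^\Z)$ for every $n$, then $z$ is not generic.
\end{lemma}
\begin{proof}
For each letter $c$, the words $\ph^n(c)$ converge from both ends. So for each $j$ and large $n$, the points $\ph^n(z')$ and $\ph^{n+1}(z')$ agree on $[-j,j)$ for all $z'$. Hence $\ph(z)=z$.

For large $j$, take an occurrence of $z_{[-j,j)}$ in some $\ph^n(w)$, and call its middle the \emph{cut}. Suppose there are growing letters on both sides of the cut. Follow the ancestors of the nearest one on each side, until they have the same parent or lie in $w$. We get a word $cud$ as in (2) and an integer $l$ such that the cut lies in $\ph^l(c)\ph^l(u)\ph^l(d)$, between the last growing letter of $\ph^l(c)$ and the first one of $\ph^l(d)$. If one side has no growing letter, the same holds with $l=n$, with $c$ or $d$ missing, and with $u$ a prefix or a suffix of $w$. Since $\ph(z)=z$, applying $\ph$ gives another such occurrence with $l+1$ in place of $l$. Passing to a subsequence, we may thus assume that $l\to\infty$ and that $(c,u,d)$ does not depend on $j$.

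If the distance from the cut to $\ph^l(u)$ is bounded along a subsequence, then neither $c$ nor $d$ is missing, and $z$ is a shift of a point of type (2). Otherwise, by symmetry, we may assume that the cut lies in the prefix \eqref{prefix} of $\ph^l(d)$, further and further from its beginning. Then $v_d\ne\eps$. If the cut stayed at bounded distance from $d'$ along a subsequence, then $d'$ would be the first growing letter of $z^+$, and the first growing letter of $\ph(z)^+$ would come strictly later. This is impossible, so $z$ is a shift of ${}^\omega\ph(v_d)^\omega$.
\end{proof}

\subsection{Proof of Theorem \ref{main} (i)}

By Lemma~\ref{desub}, each $z\in X_\sigma$ has a \emph{hierarchy}: a sequence of points $z^{(n)}\in X_\sigma$, with central letters $c_n=z^{(n)}_0$, such that
\[
z^{(0)}=z,\qquad \ph(c_{n+1})=p_nc_ns_n,\qquad z^{(n)}=T^{|p_n|}\ph(z^{(n+1)}).
\]
Then $z$ is cut into tiles $\ph^n(z_i^{(n)})$ of level $n$, and the one containing position $0$ is
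\begin{equation}\label{central}
\ph^n(c_n)=\ph^{n-1}(p_{n-1})\cdots\ph(p_1)\,p_0\,.\,c_0\,s_0\,\ph(s_1)\cdots\ph^{n-1}(s_{n-1}).
\end{equation}
For a class $K$ and $b\in K$, let $A_K$ be the set of letters of $\ph(b)$ and $\Lg_K$ the set of factors of the words $\ph^n(b)$. These sets do not depend on $b$. If $b$ is growing, let $X_K$ be the subshift generated by $\ph|_{A_K}$. Note that the images of the letters of $A_K\setminus K$ contain no letter of $K$.

\begin{proposition}\label{generic}
Let $z$ be a generic point with a hierarchy as above. There is a class $K$ such that:

(i) $c_n\in K$ for large $n$, and each of $p_n$ and $s_n$ contains a letter of $K$ for infinitely many $n$;

(ii) $|\ph(b)|_b\ge3$ for every $b\in K$;

(iii) $\Lg(z^{(n)})=\Lg_K$ for all $n$, and every word of $\Lg_K$ occurs infinitely often on each side of $z$;

(iv) $X(z)=X_K=X(z')$ for some $z'\in\F$.
\end{proposition}
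\begin{proof}
If $p_n=\eps$ for all $n\ge n_0$, then Lemma~\ref{fixed} applies to $z^{(n_0)}$. If $s_n=\eps$ for all $n\ge n_0$, it applies to $Tz^{(n_0)}$. As $\ph$ preserves the orbit of each point of $\F$, in both cases $z$ would not be generic. So $p_n$ and $s_n$ are each non-empty infinitely often, and the tiles \eqref{central} exhaust $z$.

Let $K$ be the class of a letter that occurs infinitely often in $(c_n)$. By transitivity of $\to$, we have $c_n\in K$ for large $n$. Suppose that $p_n$ has no letter of $K$ for all large $n$. Then the first letter of $K$ in $\ph(c_{n+2})$ is $c_{n+1}$, and the first one in $\ph^2(c_{n+2})$ is $c_n$. Normality gives $c_n=c_{n+1}$, so $(p_n,c_n,s_n)$ is eventually constant and $z$ is a shift of a point of type (1), a contradiction. The case of $s_n$ is symmetric. This proves (i), and (iii) follows from \eqref{central}.

By (i), the image of some letter of $K$ contains two letters of $K$. Thus $|\ph^3(b)|_b\ge2$ and $|\ph^6(b)|_b\ge4$, and normality gives (ii). We can therefore write $\ph(b)=pbs$ with $p,s\ne\eps$. The corresponding point of type (1) has language $\Lg_K$, which gives (iv).
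\end{proof}

So every transitive component of $X_\sigma$ is $X(z)$ for some $z\in\F$. A subshift of $f(X_\sigma)$ is the union of the orbit closures of its points, and $X(f(z))=f(X(z))$. This proves Theorem~\ref{main} (i).

\begin{example}
Let $\sigma:0\mapsto0,\ 1\mapsto1,\ c\mapsto0\,c\,1\,c\,1^2c\cdots1^kc\,0$. The points of type (1) generate $X_\sigma$. Up to shifts, those of type (2) are the ${}^\omega01^j0^\omega$ for $1\le j\le k$, and ${}^\omega0^\omega$ is the only one of type (3). So $X_\sigma$ has one minimal component, $k+2$ transitive components and $2^k+1$ subshifts. Unlike the number of minimal components \cite{Henry}, the last two numbers cannot be bounded in terms of $|A|$.
\end{example}

\subsection{Quasi-fixed points and minimal components}

\begin{lemma}\label{enum}
The quasi-fixed points of $X_\sigma$ are morphic and can be effectively enumerated.
\end{lemma}
\begin{proof}
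We show that they are the shifts of the points of $\F$ and of the points of type (1) built from the powers of $\ph$. All these are quasi-fixed and lie in $X_\sigma$. Conversely, let $z$ be generic with $\ph^m(z)=T^j(z)$, and let $\psi(i)$ be the position in $z$ where the image of $z_i$ begins. By Proposition~\ref{generic}, the non-decreasing function $\psi(i)-i$ goes from $-\infty$ to $+\infty$. For the largest $i$ with $\psi(i)\le i$, we get $\ph^m(z_i)=pz_is$ with $|p|=i-\psi(i)$ and $s\ne\eps$. If $p=\eps$, then $T^iz$ is fixed by $\ph^m$, contrary to Lemma~\ref{fixed}. So $T^iz$ is of type (1) for $\ph^m$.
\end{proof}

Let $K$ be the class of a generic point, and suppose that $X_K$ is minimal. Put $\Lambda_m=\max_{c\in A_K}|\ph^m(c)|$, and fix $R$ such that every word of length $R$ of $\Lg_K$ contains all of $A_K$. Then
\begin{equation}\label{R}
|\ph^m(v)|\ge\Lambda_m\qquad\text{for all $m$ and all $v\in\Lg_K$ with $|v|=R$.}
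\end{equation}
The next lemma is a standard consequence of linear recurrence, see \cite{DHS}.

\begin{lemma}\label{sep}
Let $M$ be an infinite minimal component of $f(X_\sigma)$. Then some letter grows exponentially under $\sigma$, and there is $\eta>0$ such that two occurrences of a word $u\in\Lg(M)$, in any word, begin at least $\eta|u|$ positions apart.
\end{lemma}
\begin{proof}
Any minimal component of $X_\sigma\cap f^{-1}(M)$ is mapped onto $M$. It is infinite, hence uncountable, so it has a generic point and is some $X_K$. Proposition~\ref{generic} (ii) gives the exponential growth.

By \eqref{R}, a word of $\Lg_K$ of length at most $\Lambda_m$ is a factor of some $\ph^m(v)$ with $v\in\Lg_K$ and $|v|=R+2$. These words $v$ occur with bounded gaps, and $\Lambda_{m+1}\le\Lambda_1\Lambda_m$. So there is $\kappa\ge1$ such that every factor of $M$ of length at least $\kappa n$ contains all its factors of length $n$. If $u$ had a period $\pi\le|u|/(2\kappa)$, all the factors of length $\pi+1$ would have period $\pi$ and $M$ would be finite. Take $\eta=1/(2\kappa)$.
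\end{proof}

\section{Equality of morphic words}\label{sec:words}

In this section $\ba=\sigma^\omega(a)$ and $\bb=\tau^\omega(b)$. We look for a finite certificate of the equality $f(\ba)=g(\bb)$.

\subsection{Ladders}

\begin{definition}
Let $h\ge1$ and $n_0\ge0$. Let $c$ be a letter, and let $P_0\ne\eps$, $r$ and $v$ be words such that $P_0c\preceq\ba$, $rc\preceq\sigma^h(c)$ and $v\preceq\sigma^{n_0}(c)$. The sequence $(U_j)_{j\ge0}$ given by
\[
P_{j+1}=\sigma^h(P_j)\,r,\qquad U_j=\sigma^{n_0}(P_j)\,v
\]
is a \emph{ladder} of $\ba$.
\end{definition}

\begin{remark}\label{ladder}
By induction $P_jc\preceq\ba$, so the $U_j$ are prefixes of $\ba$, and their lengths tend to infinity. They form a sequence as in Theorem~\ref{hd0l}: start from $P_0\$$, iterate $\sigma^h$ extended by $\$\mapsto r\$$, and apply $\sigma^{n_0}$ extended by $\$\mapsto v$.

Restricting $j$ to an arithmetic progression gives a ladder. A ladder for a power of $\sigma$ is a ladder for $\sigma$. A ladder of $\hat\ba$ gives a ladder of $\ba$ with the same lengths, by keeping the first letter of each block.
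\end{remark}

\begin{proposition}\label{common}
If $x=f(\ba)=g(\bb)$ is not ultimately periodic, then there are ladders $(U_j)$ of $\ba$ and $(V_j)$ of $\bb$ such that $|U_j|=|V_j|$ for all $j$.
\end{proposition}

The proof occupies the next two subsections. We call a real sequence \emph{rigid} if it is bounded and has finitely many limit points. Sums and products of rigid sequences are rigid, and so are quotients if the denominator stays away from $0$.

\begin{lemma}\label{arith}
Let $\alpha,\beta>0$ and $\nu,\nu'\ge0$. Let $(n_k)$ and $(m_k)$ be integer sequences tending to infinity, with $m_{k+1}-m_k$ bounded. Suppose that
\[
\alpha n_k+\nu\log n_k-\beta m_k-\nu'\log m_k
\]
is rigid. Then $\nu=\nu'$, there are integers $p,q\ge1$ with $p\alpha=q\beta$, and $qn_k-pm_k$ is bounded.
\end{lemma}
\begin{proof}
We have $n_k/m_k\to\beta/\alpha$. Hence $\psi(m)=\beta m+(\nu'-\nu)\log m$ has finitely many limit points modulo $\alpha$ along $(m_k)$. Every large $m$ is at bounded distance from some $m_k$, and $\psi(m+1)-\psi(m)\to\beta$. So the limit points modulo $\alpha$ of the whole sequence $\psi(m)$ form a finite non-empty set, invariant under translation by $\beta$. This gives $q\beta=p\alpha$. Then $\psi(qm)$ is congruent to $(\nu'-\nu)\log(qm)$, which is dense modulo $\alpha$ unless $\nu=\nu'$. Finally $\alpha n_k-\beta m_k$ is bounded.
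\end{proof}

\subsection{Unbounded gaps}

\begin{definition}
A \emph{gap} of $x\in\{0,1\}^{\mathbb N}$ is an occurrence of a word $10^L1$, and $L$ is its \emph{length}. A gap is \emph{new} if it is the leftmost one of its length. We say that $x$ has \emph{unbounded gaps} if it has infinitely many new gaps.
\end{definition}

\begin{lemma}\label{gaps}
Suppose that $\sigma$ is normal and that $f(\ba)\in\{0,1\}^{\mathbb N}$ has unbounded gaps. Let $E_k$ be the prefix of $\ba$ that stops just before the final $1$ of the $k$-th new gap. There are a finite set $\mathscr U$ of ladders and integers $n_k$ such that:

(i) for large $k$, we have $E_k=U_{n_k}$ for some $U\in\mathscr U$;

(ii) $n_{k+1}-n_k$ is bounded and $n_k\asymp k$;

(iii) for $U\in\mathscr U$, we have $\sigma^n(a)\preceq U_n\preceq\sigma^{n+O(1)}(a)$, and $(|U_n|_c)_n$ is regular for every letter $c$.
\end{lemma}
\begin{proof}
The \emph{level} of a gap is the largest $n$ such that the gap is not inside a tile of level $n$. Choose $k_0$ such that $\sigma^{k_0-1}(a)$ contains every letter. A new gap of level $n$ lies in a tile $\sigma^{n+1}(\ba_i)$, and $i$ must be the first position of the letter $\ba_i$. Thus
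\begin{equation}\label{window}
\text{a new gap of level $n$ lies in $\sigma^{n+k_0}(a)$ and not in $\sigma^n(a)$.}
\end{equation}
Its final $1$ is the first $1$ of a tile $\sigma^n(c)$ that follows $\sigma^n(p)$, where $pc\preceq\sigma^{k_0}(a)$ and $p\ne\eps$. In particular the number of new gaps of each level is bounded.

Call a letter $c$ \emph{active} if $f\sigma(c)$ contains a $1$. By normality, this is equivalent to $1\sqsubset f\sigma^n(c)$ for any given $n\ge1$, and to $\sigma(c)$ containing an active letter. For an active $c$, let $c'$ be the first active letter of $\sigma(c)$. By normality it is also the first active letter of $\sigma(c')$. Write $r_0c'\preceq\sigma(c)$ and $rc'\preceq\sigma(c')$ with no active letter in $r_0r$, and let $v$ be the prefix of $\sigma(c')$ before its first $1$. For $n\ge2$, the prefix of $\sigma^n(c)$ before its first $1$ is
\begin{equation}\label{leading}
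\sigma^{n-1}(r_0)\,\sigma^{n-2}(r)\cdots\sigma(r)\,v .
\end{equation}
Preceded by $\sigma^n(p)$, this is the term of index $n-2$ of the ladder with $h=n_0=1$, letter $c'$ and $P_0=\sigma(p)r_0$. Let $\mathscr U$ be the set of these ladders, and let $n_k+2$ be the level of the $k$-th new gap. Then (i) holds, and (iii) follows from Lemma~\ref{regular}.

The gaps of level $n\ge2$ come from the factors $c_1uc_2$ of the images of letters, where $c_1,c_2$ are active and $u$ has no active letter. By \eqref{leading} and its mirror image, the length of the gap given by $c_1uc_2$ is a regular function of $n$. One of these finitely many functions is unbounded, so their maximum $H(n)$ is eventually strictly increasing. For large $n$, every gap of level less than $n$ is therefore shorter than $H(n)$, while $\sigma^{n+k_0}(a)$ contains a gap of length $H(n)$. The new gap of that length has its level in $[n,n+k_0)$.

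So every late interval of $k_0$ levels carries at least one new gap, and boundedly many. By \eqref{window}, a new gap of level $n$ can precede a new gap of level $n'$ only if $n<n'+k_0$. These facts give (ii).
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{common}, first case}]
Suppose that some factor occurs in $x$ infinitely often, with unbounded distances between consecutive occurrences. By Remark~\ref{ladder} we can pass to normal powers of the block substitutions and replace $x$ with the indicator word of this factor. Lemma~\ref{gaps} now applies to both presentations, and the new gaps are the same. So for large $k$,
\begin{equation}\label{sync}
|U_{n_k}|=|V_{m_k}|,
\end{equation}
where $U$ and $V$ depend on $k$ and belong to finite sets of ladders of $\ba$ and $\bb$, and where $n_k\asymp k\asymp m_k$.

Write $|\sigma^n(a)|\asymp n^\nu\lambda^n$ and $|\tau^m(b)|\asymp m^{\nu'}\mu^m$. By Lemma~\ref{gaps} (iii), the ratios $|U_n|/(n^\nu\lambda^n)$ and $|V_m|/(m^{\nu'}\mu^m)$ have positive limits for each of these ladders. Since $n_k\asymp m_k$, either $\lambda,\mu>1$, or $\lambda=\mu=1$ and $\nu=\nu'\ge1$.

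If $\lambda,\mu>1$, take logarithms in \eqref{sync} and apply Lemma~\ref{arith}. Otherwise $|U_n|$ is eventually a polynomial, whose leading term $(\alpha n)^\nu$ is that of $|\sigma^n(a)|$. Hence $|U_n|^{1/\nu}-\alpha n$ converges. Similarly $|V_m|^{1/\nu}-\beta m$ converges, with $\beta$ independent of $V$. So $\alpha n_k-\beta m_k$ is rigid, and Lemma~\ref{arith} applies without logarithmic terms.

In both cases $qn_k-pm_k$ is bounded for some integers $p,q\ge1$. By the pigeonhole principle, there are $U,V,n,m$ such that $|U_{n+pj}|=|V_{m+qj}|$ for infinitely many $j$. By Theorem~\ref{sml} this holds on an infinite arithmetic progression, which gives the two ladders.
\end{proof}

\subsection{Bounded gaps}

\begin{proof}[\textbf{Proof of Proposition \ref{common}, second case}]
Suppose now that every factor occurring infinitely often in $x$ does so at bounded distances. These factors form the language of a minimal subshift $M$, contained in $f(X_\sigma)$ and in $g(X_\tau)$. It is infinite because $x$ is not ultimately periodic.

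We may assume that $\sigma$ and $\tau$ are normal. Write $|\sigma^n(a)|\asymp\gamma(n)=n^\nu\lambda^n$ and $|\tau^m(b)|\asymp\delta(m)=m^{\nu'}\mu^m$. By Lemma~\ref{sep}, $\lambda,\mu>1$. The limits
\[
\ell(u)=\lim|\sigma^n(u)|/\gamma(n),\qquad \ell'(v)=\lim|\tau^m(v)|/\delta(m)
\]
exist and are additive, with $\ell\sigma=\lambda\ell$ and $\ell'\tau=\mu\ell'$. Call a letter, and its tiles, \emph{heavy} if its limit is positive. Both $\ba$ and $\bb$ contain infinitely many occurrences of heavy letters.

\medskip\noindent\emph{Step 1: matching the growth rates.}
Fix a heavy letter $b'$ occurring infinitely often in $\bb$, and $\zeta>0$ with $3\zeta\max_c\ell(c)<\ell'(b')$. For large $m$, let $n$ be the largest integer with $\gamma(n)\le\zeta\delta(m)$, so that $\gamma(n)\asymp\delta(m)$. We have $g\tau^m(b')\in\Lg(M)$. By Lemma~\ref{sep}, the total number of occurrences in this word of the words $f\sigma^n(c)$, for $c$ heavy, is less than a constant $H$.

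Consider the tiles of level $m$ given by the first $H$ occurrences of $b'$ in $\bb$. They lie in a prefix of length $O(\gamma(n))$, so they are covered by a bounded number of initial tiles of level $n$ of $\ba$. Among the latter, those that are not heavy have total length $o(\gamma(n))$. By the choice of $\zeta$, each of our $H$ tiles contains a whole heavy tile $\sigma^n(c)$ when $m$ is large. Two of them do so with the same letter $c$ and at the same position. Measuring the distance between them in both ways gives $|\sigma^n(u)|=|\tau^m(v)|$, where $u$ and $v$ begin with heavy letters and belong to finite sets independent of $m$.

Hence $\gamma(n)/\delta(m)=\ell'(v)/\ell(u)+o(1)$, and $\log\gamma(n)-\log\delta(m)$ is rigid. Lemma~\ref{arith} gives $\nu=\nu'$ and $\lambda^p=\mu^q$. Replacing $\sigma$ and $\tau$ with powers, and redefining $\ell$ and $\ell'$ accordingly, we may assume that $\gamma=\delta$. Taking a further common power, we may also assume that no quotient of two distinct non-zero numbers among the eigenvalues of the two incidence matrices is a root of unity.

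\medskip\noindent\emph{Step 2: large overlaps.}
The intervals $I_i=[\ell(\ba_{[0,i)}),\ell(\ba_{[0,i]}))$, some of them empty, partition $[0,\infty)$. The interval $\lambda I_i$ is the union of the intervals of the letters of the tile $\sigma(\ba_i)$. Define $J_j$ in the same way from $\bb$, and let $\rho$ be the least positive length of all these intervals.

Fix a large real number $\xi$, and define $i_k$ and $j_k$ by $\lambda^k\xi\in I_{i_k}\cap J_{j_k}$. As $\xi$ is large, $i_k,j_k\ge1$ and each letter $\ba_{i_k}$ occurs infinitely often in $\ba$. Let $o_k>0$ be the length of $I_{i_k}\cap J_{j_k}$. If $o_k<\rho/\lambda$, this intersection is shorter than both intervals, so it lies at one end of each. Its dilation by $\lambda$ is shorter than $\rho$, so it is not subdivided, and $o_{k+1}=\lambda o_k$. Hence $o_k\ge\rho/\lambda$ for all $k$ in an infinite set $G$. Shrinking $G$, we may assume that $(\ba_{i_k},\bb_{j_k})=(c,d)$ is constant on $G$.

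\medskip\noindent\emph{Step 3: a repeated overlap.}
For large $n$, count the relative positions in which $f\sigma^n(c)$ and $g\tau^n(d)$ overlap and agree on at least $\rho\gamma(n)/(2\lambda)$ letters. Cut $f\sigma^n(c)\in\Lg(M)$ into blocks of length $\lfloor\rho\gamma(n)/(4\lambda)\rfloor$ and a remainder. There are boundedly many blocks, the overlap contains one of them, and by Lemma~\ref{sep} each block has boundedly many occurrences in $g\tau^n(d)$. So the count is less than a constant $H'$.

Put $p_k=\ba_{[0,i_k)}$, $q_k=\bb_{[0,j_k)}$ and $\Delta_k(n)=|\sigma^n(p_k)|-|\tau^n(q_k)|$. For each $k\in G$ and all large $n$, the integer $\Delta_k(n)$ is one of these relative positions. Among any $H'$ elements of $G$ there are thus $k<k'$ with $\Delta_k(n)=\Delta_{k'}(n)$ for infinitely many $n$. By Theorem~\ref{sml}, this equality holds for all $n\ge n_0$.

Let $h=k'-k$. Since the intervals are nested, $p_{k'}=\sigma^h(p_k)r$ and $q_{k'}=\tau^h(q_k)r'$, with $rc\preceq\sigma^h(c)$ and $r'd\preceq\tau^h(d)$. Define
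\[
P_0=p_k,\quad P_{j+1}=\sigma^h(P_j)r,\qquad Q_0=q_k,\quad Q_{j+1}=\tau^h(Q_j)r',
\]
and $D_j(n)=|\sigma^n(P_j)|-|\tau^n(Q_j)|$. Then $D_{j+1}(n)=D_j(n+h)+|\sigma^n(r)|-|\tau^n(r')|$, and $D_1(n)=D_0(n)$ for $n\ge n_0$. By induction, $D_j(n)=D_0(n)$ for all $j$ and all $n\ge n_0$.

Increase $n_0$ so that the tiles $\sigma^{n_0}(\ba_{i_k})$ and $\tau^{n_0}(\bb_{j_k})$ overlap. There are then $v\preceq\sigma^{n_0}(c)$ and $v'\preceq\tau^{n_0}(d)$ with $D_0(n_0)=|v'|-|v|$. The ladders $\sigma^{n_0}(P_j)v$ and $\tau^{n_0}(Q_j)v'$ have the same lengths.
\end{proof}

\subsection{Proof of Theorem \ref{words}}

Given $x=f(\ba)$ and $y=g(\bb)$, run three searches in parallel.

(1) Look for a position where $x$ and $y$ differ.

(2) Look for words $u$ and $v\neq\eps$ with $x=uv^\omega=y$. Each pair can be tested: $x=uv^\omega$ means that $uv\preceq x$ and that every factor of length $|v|+1$ of $T^{|u|}x$ begins and ends with the same letter.

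(3) Look for ladders of $\ba$ and $\bb$ with $f(U_j)=g(V_j)$ for all $j$. Each pair can be tested by Remark~\ref{ladder} and Theorem~\ref{hd0l}.

If $x\ne y$, only the first search succeeds. If $x=y$, then the second or the third one succeeds, by Proposition~\ref{common}.\qed

\section{Morphic points}\label{sec:points}

We now apply Section~\ref{sec:comp} to $\tau$. Thus $\ph$ is a normal power of $\tau$, and a generic point $y\in X_\tau$ has a class $K$ and a hierarchy $y^{(m)}$, with $\ph(c_{m+1})=p_mc_ms_m$. If $y^{(m)}=y^{(m')}$ for some $m<m'$, then $y^{(m)}$ is quasi-fixed, and so is $y$.

\subsection{The minimal case}

The next statement is essentially known \cite{HZ,Krawczyk}. We give a proof that allows bounded letters and uses only one half of the point.

\begin{proposition}\label{mincase}
Let $y\in X_\tau$ and let $g$ be a coding. Suppose that $X(y)$ is minimal, that $g(y)$ is not periodic and that $x=g(y)^+$ is morphic. Then $y$ is quasi-fixed.
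\end{proposition}
\begin{proof}
We may assume that $y$ is generic, so that $X(y)=X_K$. We use \eqref{R}, and Lemma~\ref{sep} for $M=g(X_K)$.

We first show that, for each $m$, the map $y'\mapsto g\ph^m(y'^+)$ has finite fibers on $X_K$. Fix a value $x'$ and an integer $k$. Write a point of the fiber as $y'=T^j\ph^k(y'')$, with $y''\in X_K$ and $0\le j<|\ph^k(y''_0)|$. The prefix of $x'$ of length $\Lambda_{m+k}$ occurs in $g\ph^{m+k}(y''_{[0,R]})$ at a position less than $\Lambda_{m+k}$, and this position together with $y_0''$ determines $j$. So the pair $(y''_{[-R,R]},j)$ takes at most $|A_K|^{2R+1}(1+1/\eta)$ values. It determines $y'$ on $[-\Lambda_k,\Lambda_k]$. Letting $k\to\infty$ gives the same bound for the fiber.

By Theorem~\ref{ur}, $x=f(\ba)$ where $\ba=\sigma^\omega(a)$ and $\sigma$ is primitive. Given $m$, let $n$ be the least integer such that $|\sigma^n(c)|\ge\Lambda_m$ for all $c$. By primitivity these lengths are $O(\Lambda_m)$. We have $g\ph^m(y^{(m)+})=Q_0x$, where $Q_0$ is a proper prefix of $g\ph^m(c_m)$. Define successively words $v_i$ and $Q_{i+1}$, and letters $d_i$, by
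\begin{equation}\label{edge}
Q_i\,f\sigma^n(\ba_i)=g\ph^m(v_i)\,Q_{i+1},
\end{equation}
where $v_0\cdots v_id_i\preceq y^{(m)+}$ and $Q_{i+1}$ is a proper prefix of $g\ph^m(d_i)$. The $v_i$ are non-empty, and by \eqref{R} their lengths are bounded independently of $m$. The word $f\sigma^n(\ba_i)$ occurs in $g\ph^m(v_id_i)$ at position $|Q_i|<\Lambda_m$. By Lemma~\ref{sep}, the number of distinct words $Q_i$ is also bounded independently of $m$.

Let $\Gamma_m$ be the transducer whose states are the words $Q_i$, with initial state $Q_0$, and with an edge from $Q_i$ to $Q_{i+1}$ reading $\ba_i$ and writing $v_i$. Let $S_m$ be the set of $y'\in X_K$ such that $y'^+$ is an output of $\Gamma_m$ on the input $\ba$. Then $y^{(m)}\in S_m$. By \eqref{edge}, every $y'\in S_m$ satisfies $g\ph^m(y'^+)=Q_0x$, so $S_m$ is finite. Up to renaming the states there are finitely many transducers $\Gamma_m$, hence finitely many sets $S_m$. So two of the points $y^{(m)}$ are equal.
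\end{proof}

\subsection{The non-minimal case}

Here the tiles of a given level may have very different lengths. We measure them instead by the number of marks they contain, and we use the new gaps to locate the origin in its tiles.

\begin{proposition}\label{nonmin}
Let $y\in X_\tau$ and let $\chi$ be a coding with values in $\{0,1\}$. Suppose that $\chi$ vanishes on all the letters of every proper subshift of $X(y)$, and that $x=\chi(y)^+$ is morphic with unbounded gaps. Then $y$ is quasi-fixed.
\end{proposition}
\begin{proof}
We may assume that $y$ is generic. An occurrence of a letter $c$ with $\chi(c)=1$ is a \emph{mark}, and $N(u)$ is the number of marks in $u$. Put $D=A_K\setminus K$.

\medskip\noindent\emph{Step 1: counting marks.}
The function $N$ is bounded on $\Lg_K\cap D^*$, say by $N_0$. Otherwise compactness would give a point with a mark in $X_K\cap D^\Z$, which would be a proper subshift of $X(y)$. Note that $\Lg_K\cap D^*$ is stable under $\ph$.

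Let $\theta$ be the Perron eigenvalue of $M_K$; we have $\theta>1$ by Proposition~\ref{generic} (ii). Write $|u|_K$ for the number of letters of $K$ in $u$. The image of each $c\in K$ contains a mark, so
\[
|\ph^{m-1}(c)|_K\le N(\ph^m(c))\le(N_0+1)\,(|\ph^m(c)|_K+1),
\]
and $N(\ph^m(c))\asymp\theta^m$. By Lemma~\ref{regular}, $\ell(u)=\lim N(\ph^m(u))/\theta^m$ exists for $u\in A_K^*$. This function is additive, positive on $K$, zero on $D$, and satisfies $\ell\ph=\theta\ell$.

Let $t_m$ be the number of marks at negative positions in the central tile $\ph^m(c_m)$ of $y$. Then
\begin{equation}\label{tm}
0\le t_m\le N(\ph^m(c_m)),\qquad t_{m+1}=t_m+N(\ph^m(p_m)).
\end{equation}

\medskip\noindent\emph{Step 2: new gaps cross tile boundaries.}
Say that the $k$-th new gap of $x$ joins the marks number $i_k$ and $i_k+1$. A factor of $y$ containing no whole tile $\ph^{m+1}(c)$ with $c\in K$ is covered by two tiles of level $m+1$ and a word of $\Lg_K\cap D^*$, so it has $O(\theta^m)$ marks. Hence there is $\kappa$ such that, if $i_k\ge\kappa\theta^m$, such a tile occurs in $y^+$ before the $k$-th new gap. This tile contains $\ph^m(d)$ for every $d\in A_K$. The gap, being new, therefore cannot lie inside a tile of level $m$. So $t_m+i_k=N(\ph^m(v))$ for a prefix $v$ of $y^{(m)+}$.

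Fix $\kappa'>\kappa$. If $\kappa\theta^m\le i_k\le\kappa'\theta^m$, then $|v|_K$ is bounded, and Step 1 gives
\begin{equation}\label{comb}
t_m+i_k=\sum_{c\in K}|v|_c\,N(\ph^m(c))+O(1)\qquad\text{with }|v|_c=O(1).
\end{equation}
The constants do not depend on $k$ or $m$. In particular $[\kappa\theta^m,\kappa\theta^{m+1}]$ contains a bounded number of the $i_k$, so $i_k$ grows at least exponentially with $k$.

\medskip\noindent\emph{Step 3: the sequence $t_m/\theta^m$ is rigid.}
Write $x=f(\sigma^\omega(a))$ with $\sigma$ normal, and $|f\sigma^n(a)|_1\asymp\gamma(n)=n^\nu\lambda^n$. We have $i_k=|f(E_k)|_1$ in Lemma~\ref{gaps}. By that lemma, $i_k/\gamma(n_k)$ is rigid and stays away from $0$, and $i_{k+1}=O(i_k)$. Since $n_k\asymp k$, Step 2 forces $\lambda>1$.

Given $m$, let $i=i_k$ be the first term that is at least $\kappa\theta^m$, and let $i'=i_{k'}$ be the first that is at least $2i$. We regard these as functions of $m$. Both are $\asymp\theta^m$, so $n_{k'}-n_k$ is bounded. Thus $i/\gamma(n_k)$ and $i'/\gamma(n_k)$ are rigid, and so is $i/(i'-i)$. By \eqref{comb}, $(t_m+i)/\theta^m$ and $(t_m+i')/\theta^m$ are rigid, and so is their difference. Therefore
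\[
\frac{t_m}{\theta^m}=\frac{t_m+i}{\theta^m}-\frac{i}{i'-i}\cdot\frac{i'-i}{\theta^m}
\]
is rigid.

\medskip\noindent\emph{Step 4: the hierarchy is eventually periodic.}
Write $t_m/\theta^m=\xi_m+o(1)$, where $\xi_m$ takes finitely many values. A sequence that takes finitely many values and tends to $0$ is eventually zero. So \eqref{tm} gives, for large $m$,
\[
0\le\xi_m\le\ell(c_m),\qquad\theta\xi_{m+1}=\ell(p_m)+\xi_m .
\]
It follows that $\theta(\ell(c_{m+1})-\xi_{m+1})=\ell(c_m)-\xi_m+\ell(s_m)$. By Proposition~\ref{generic} (i), $\ell(s_m)>0$ infinitely often. Hence $\xi_m<\ell(c_m)$ for all large $m$, and
\[
\ell(p_m)\le\theta\xi_{m+1}<\ell(p_mc_m).
\]
These inequalities single out the factorization $\ph(c_{m+1})=p_mc_ms_m$. So the pair $e_{m+1}=(c_{m+1},\xi_{m+1})$ determines $(p_m,c_m,s_m)$ and $e_m$, by a rule that does not depend on $m$. Say $e_m=\Phi(e_{m+1})$, where $\Phi$ is a self-map of a finite set. For large $m$, the pair $e_m$ lies in the image of every iterate of $\Phi$, and $\Phi$ permutes the set of such pairs. Thus $(e_m)$ and $(p_m,c_m,s_m)$ are eventually periodic. The central tiles exhaust each $y^{(m)}$, so by \eqref{central} two of these points are equal.
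\end{proof}

\subsection{Proof of Theorem \ref{points}}

Lemma~\ref{enum} shows that (c) implies (a), and (a) implies (b) by definition. Assume (b). By Theorem~\ref{main} (i), $X_\tau$ has finitely many subshifts. Among those whose image under $g$ contains $z$, take one, $Z$, that is minimal for inclusion. Pick $y\in Z$ with $g(y)=z$, so that $Z=X(y)$. If $y$ is not generic we are done, so assume that it is.

Suppose that $Z$ is a minimal subshift. If $z$ is not periodic, Proposition~\ref{mincase} applies. If $z$ is periodic, then $g(Z)$ is its orbit. As $Z$ contains a point of $\F$, a shift of that point is mapped to $z$.

Suppose now that $Z$ has proper subshifts. For each of them, say $Z'$, we have $z\notin g(Z')$. As they are finitely many, a long central factor $w$ of $z$ belongs to none of the languages $\Lg(g(Z'))$. By Proposition~\ref{generic} (iii), $z^+$ contains $w$ infinitely often, and also contains arbitrarily long factors avoiding $w$. So the indicator word of $w$ in $z^+$, which is morphic, has unbounded gaps. Pass to blocks of length $|w|$, and put $\chi(u)=1$ exactly when $g(u)=w$. Proposition~\ref{nonmin} applies to $\hat y\in X_{\hat\tau}$. Hence $\hat y$ is quasi-fixed, and so is $y$.\qed

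\begin{remark}
The proof finds $y$ inside any prescribed subshift of $X_\tau$ whose image contains $z$. Applying this to $\{\hat y\mid y\in X_\tau\}\subset X_{\hat\tau}$ shows that Theorem~\ref{points} remains true when $g$ is any factor map onto a subshift, which is the setting of \cite{Krawczyk}.
\end{remark}

\section{Computing the lattice}\label{sec:lattice}

\begin{proof}[\textbf{Proof of Corollary \ref{decide}}]
(i) Let $Y=g(X_\tau)$. By Theorem~\ref{main} (i), $\Lg(Y)$ is the union of the languages of finitely many known morphic points, so it is decidable. We run two searches. The first looks for a factor of $z$ outside $\Lg(Y)$, and succeeds exactly when $z\notin Y$. The second enumerates the quasi-fixed points $y\in X_\tau$ by Lemma~\ref{enum}, and tests whether $g(y)^+=z^+$ and $g(y)^-=z^-$ by Theorem~\ref{words}. By Theorem~\ref{points}, it succeeds exactly when $z\in Y$.

(ii) We have $f(X_\sigma)\subset Y$ if and only if $f(z)\in Y$ for every $z\in\F$.

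(iii) Let $y=g(\tau^\omega(b))$. Failure of the inclusion is witnessed by a factor, so it suffices to find a witness when it holds. It holds if and only if every prefix of $x$ occurs in $y$. The positions of these occurrences either have a constant subsequence or tend to infinity. By compactness, the inclusion therefore holds if and only if $x$ is a suffix of $y$ or $x=z^+$ for some $z\in g(X_\tau)$. In the latter case $z$ is the image of a quasi-fixed point of $X_\tau$, by Theorem~\ref{points}. We enumerate these two families of morphic words and compare each one with $x$ by Theorem~\ref{words}.

(iv) A word $x$ is recurrent if and only if $\Lg(x)\subset\Lg(Tx)$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main} (ii)}]
For $z'\in\F$, the subshift $X(f(z'))$ is effectively morphic. Indeed, according to its type, the language of $z'$ is the set of factors of the words $\ph^n(c)$, of the words $\ph^n(w)$ for a suitable $w$ described below, or of the powers of $\ph(v)$. The first and last cases are covered by Lemma~\ref{erasing} (ii), using a letter $\$\mapsto\$\ph(v)$ for the last one.

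For type (2), write $z'=\cdots\ph(p)\,p\,u\,s\,\ph(s)\cdots$ up to a shift, with $p,s\neq\eps$ and $u$ a finite word. Extend $\ph$ to new letters by $\#\mapsto\#$ and $\$\mapsto\$s$, and by $@\mapsto p@$. Take $w=@\#\$$, then send $\#$ to $u$ and erase $@$ and $\$$. The words obtained from $\ph^n(w)$ exhaust $z'$, and Lemma~\ref{erasing} (ii) applies again.

By Corollary~\ref{decide} (i), we can now compute the preorder on $\F$ given by $z\le z'$ when $f(z)\in X(f(z'))$. The union indexed by $S$ is contained in the union indexed by $S'$ if and only if every element of $S$ is below an element of $S'$. So the subshifts of $f(X_\sigma)$ correspond to the non-empty down-sets of this preorder, the transitive components to its equivalence classes, and the minimal components to its minimal classes.
\end{proof}

\section{Discussion}

Our algorithms search for a certificate, and we give no bound on their running time. Such a bound would require an estimate of the size of the ladders in Proposition~\ref{common}.

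Corollary~\ref{decide} (iii) is about infinite words, and extending it to the factors of arbitrary sequences $f\sigma^n(w)$ meets a number-theoretic obstacle. Let $u_n$ and $v_n$ be the lengths of two such sequences. The words $\#1^n\#0^{u_n}$ again form such a sequence, and they are all factors of words $\#1^m\#0^{v_m}$ if and only if $u_n\le v_n$ for all $n$. Every integer linear recurrence sequence is a difference $v_n-u_n$. So this extension is at least as hard as the Positivity Problem for linear recurrences.

Finally, we do not know whether conjugacy of morphic subshifts is decidable. This is asked in \cite{BPR} for substitution subshifts, and is known in the minimal case \cite{DL}.

\end{document}
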